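# On Brody maps of maximal growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the compact Kähler manifolds of dimension $n$ that receive a Lipschitz holomorphic map from $\mathbf C^n$ of nonzero asymptotic degree. The simply connected ones are exactly the products of projective spaces.

*Keywords: Brody maps, elliptic manifolds, rational curves. MSC: 32H30, 32J27, 14M22.*

## 0. Introduction

Our subject is the value distribution of equidimensional Brody maps. Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n$. A *Brody map* is a holomorphic map $f:\mathbf C^n\to X$ with bounded differential. The volume it covers on the ball of radius $r$,
$$V(r)=\int_{B_r}f^*\omega^n,$$
is $O(r^{2n})$. We say that $f$ has *maximal growth*, or nonzero asymptotic degree, if $\limsup V(r)/r^{2n}>0$.

Gromov [9] calls a closed manifold elliptic when it receives a Lipschitz map of nonzero asymptotic degree from Euclidean space, and asks which manifolds are elliptic. Berdnikov, Guth and Manin [1] showed that their real cohomology embeds in an exterior algebra. We solve the holomorphic form of this problem for Kähler manifolds. The smooth problem is not addressed here.

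In dimension 1 the answer is $P^1$ and the elliptic curves. In higher dimension it was known, as far as we are aware, only for periodic maps, that is for holomorphic images of tori. After work of Debarre [5], Hwang and Mok [10] proved that a Fano manifold of Picard number one which is the image of an abelian variety is a projective space. Demailly, Hwang and Peternell [6] then showed that any smooth image of a torus has a finite étale cover which is the product of a torus and of projective spaces. For simply connected manifolds, periodicity turns out to be unnecessary.

**Theorem 1.** *A simply connected compact Kähler manifold receives a Brody map of maximal growth if and only if it is a product of projective spaces.*

Thus $V(r)=o(r^{2n})$ for every Brody map to a quadric of dimension at least 3, or to a Grassmannian other than a projective space. The obstruction is not topological: it applies to the Hirzebruch surface $F_2$, which is diffeomorphic to $P^1\times P^1$.

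With a fundamental group, new examples appear.

**Theorem 2.** *A compact Kähler manifold receives a Brody map of maximal growth if and only if it is the quotient of $\mathbf C^a\times P^{n_1}\times\dots\times P^{n_l}$ by a discrete group acting freely by holomorphic isometries.*

The factors carry Euclidean and Fubini–Study metrics. For instance, let $N$ be a line bundle of degree zero and infinite order on an elliptic curve. The surface $P(\mathcal O\oplus N)$ is in this list, although by [6] it is not the image of a torus.

The proof also gives a uniform statement on balls.

**Corollary.** *Suppose that $X$ is not in the list of Theorem 2. Then $\int_{B_r}f^*\omega^n=o(r^{2n})$, uniformly over all 1-Lipschitz holomorphic maps $f:B_r\to X$.*

We replace the torus by a translation invariant measure on the space of Brody maps, an object studied for curves by Tsukamoto [14]. Typical maps have no defect along hypersurfaces. This is proved by rescaling potentials, a technique of Eremenko and Sodin [7] which Da Costa and Duval [4] applied to Brody curves. It yields a Liouville theorem on the preimages of rational curves. The idea of pulling back conormal sections of these curves is due to Hwang and Mok [10]. An averaging argument then splits the tangent bundle.

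## 1. Theorem 1

### a) Potential lemmas

The letter $C$ denotes various constants, $\beta$ is the Euclidean Kähler form, and $dd^c$ is normalized by $dd^c\log|z|=\delta_0$.

Let $\mathcal B$ be the space of holomorphic maps $g:\mathbf C^n\to X$ with $g^*\omega\le\beta$. It is compact, and $\mathbf C^n$ acts on it by translations. Define $J=J_g\ge 0$ by $g^*\omega^n=J^2\beta^n$. Then $J\le1$ and $\|dg^{-1}\|\le 1/J$.

A *dominating measure* is an ergodic invariant probability $\mu$ on $\mathcal B$ such that $J_g\not\equiv0$ almost surely. By rescaling, its existence does not depend on $\omega$.

**Lemma 1.** *Let $f_j:B_{r_j}\to X$ be holomorphic, with $r_j\to\infty$, $f_j^*\omega\le\beta$ and $\int f_j^*\omega^n\ge r_j^{2n}/C$. Then $X$ has a dominating measure.*

*Proof.* Extend $f_j$ to $\mathbf C^n$ using the projection onto the closed ball. In the compact space of 1-Lipschitz maps, average the Dirac masses at $f_j(\cdot+a)$ over $a\in B_{r_j}$. Any limit measure is invariant.

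The maps that are holomorphic on a given ball form a closed set whose mass tends to 1. So the limit is carried by $\mathcal B$. The function $J(0)^2$ is continuous on these closed sets, so it has positive mean. Take an ergodic component with the same property. ∎

From now on we fix a dominating measure $\mu$. A Borel family $\alpha_g$ of functions, forms or measures on $\mathbf C^n$ is *stationary* if translating $g$ translates $\alpha_g$. By the ergodic theorem, a stationary positive measure whose mass on $B_r$ is almost surely $o(r^{2n})$ vanishes almost surely.

The mean of a bounded stationary form is the constant form $M(\alpha)=\int\alpha_g(0)\,d\mu(g)$. If $\alpha$ has bounded derivatives, invariance gives $M(d\alpha)=0$. By Cauchy's inequalities this applies to pull-backs of smooth forms on $X$. Hence there is $\delta>0$ such that
$$M(g^*\Omega)=\delta\Big(\int_X\Omega\Big)\beta^n \tag{1}$$
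for every form $\Omega$ of top degree.

For closed forms $\alpha,\alpha'$ on $X$ we have, in the spirit of [1],
$$M(g^*\alpha\wedge g^*\alpha')=M(g^*\alpha)\wedge M(g^*\alpha'). \tag{2}$$
Indeed, $g^*\alpha$ differs from any of its translates by the differential of a stationary form with bounded derivatives. On the left we may therefore replace it by the average of its translates over $B_r$. This average tends to $M(g^*\alpha)$ by the ergodic theorem.

The basic estimate is the following.

**Lemma 2.** *Let $u$ be a stationary family of quasi-plurisubharmonic functions with $u\le C$, $dd^cu\ge-C\beta$ and $u\not\equiv-\infty$. Then almost surely $\int_{B_r}|u|\,\beta^n=o(r^{2n+2})$.*

*Proof.* Put $u_r(z)=r^{-2}u(rz)$. By the ergodic theorem, the set $(u<-m)$ has density $\mu(u(0)<-m)$. This tends to 0 as $m\to\infty$, since $u(0)$ is almost surely finite by Fubini. So $u_r\to0$ in measure on every ball.

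The functions $u_r+C|z|^2$ are plurisubharmonic and locally uniformly bounded above. No sequence of them tends to $-\infty$, so they are relatively compact in $L^1_{\rm loc}$. Hence $u_r\to0$ in $L^1_{\rm loc}$. ∎

**Lemma 3.** *Let $u$ be as above. Let $\theta$ and $\gamma$ be smooth bounded stationary forms of bidegrees $(1,1)$ and $(n-1,n-1)$. Assume that $\gamma$ is closed and positive, and that $S=dd^cu+\theta\ge0$. Then $S\wedge\gamma$ is almost surely zero if $M(\theta\wedge\gamma)=0$, and almost surely nonzero otherwise.*

*Proof.* Take a radial cut-off function $\phi\ge0$, equal to 1 on $B_1$ and supported in $B_2$. Put $\phi_r(z)=\phi(z/r)$. By Lemma 2,
$$\int\phi_r\,dd^cu\wedge\gamma=\int u\,dd^c\phi_r\wedge\gamma=o(r^{2n}).$$
So $r^{-2n}\int\phi_r\,S\wedge\gamma$ tends almost surely to $\int\phi\,M(\theta\wedge\gamma)$. The lemma follows because $S\wedge\gamma$ is a stationary positive measure. ∎

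In particular no hypersurface is avoided.

**Lemma 4.** *Let $D\subset X$ be an irreducible hypersurface. Almost surely, $g^{-1}(D)$ has a component on which $g$ has generic rank $n-1$.*

*Proof.* Let $s$ be the section of $\mathcal O(D)$ defining $D$. Apply Lemma 3 with $u=\log\|s\circ g\|$, with $\theta$ the pull-back of the curvature, and with $\gamma=g^*\omega^{n-1}$. Then $S$ is the divisor of $s\circ g$. By (1), $M(\theta\wedge\gamma)=\delta\big(\int_D\omega^{n-1}\big)\beta^n\neq0$. ∎

### b) Preimages of rational curves

In this paragraph and the next, $X$ is uniruled. Our reference for rational curves is [11].

A nonconstant map $c:P^1\to X$ is *free* if $c^*T_X$ is globally generated. Then $c^*T_X=T_c^+\oplus\mathcal O^q$, where the ample part $T^+_c$ is the annihilator of $H^0(c^*\Omega_X)$. Outside a set of measure zero, every rational curve through a point of $X$ is free. We call such points *very general*.

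Choose a free curve of least area, and let $H$ be its connected component in the manifold of free maps. The evaluation $e:P^1\times H\to X$ is a submersion. Let $H^\circ\subset H$ be the dense Zariski open set where $q$ is minimal, and put $k=n-q\ge1$. We get a holomorphic map
$$\tau:P^1\times H^\circ\to \mathrm{Gr}_k(T_X),\qquad \tau(t,c)=T^+_{c,t}.$$
The components of the Douady space of $P^1\times X$ are compact [8]. So $P^1\times H$ is Zariski open in a compact irreducible space, to which $e$ and $\tau$ extend meromorphically. In particular their images are constructible.

For $g\in\mathcal B$ consider the complex manifold
$$\Sigma_g=\{(z,t,c)\in\mathbf C^n\times P^1\times H:\ g(z)=c(t)\},$$
and let $\Sigma_{g,c}$ be its fibre over $c$. By Sard's theorem almost every fibre is *regular*, meaning that $g$ and $c$ are transverse. A regular fibre is a smooth curve, proper over $\mathbf C^n$.

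**Lemma 5.** *Let $\Phi_g$ be a stationary family of maps to $\mathbf C^N$, defined on the part of $\Sigma_g$ lying over a fixed open subset of $H$. Assume that $\Phi_g$ is holomorphic on the regular fibres and that $|\Phi_g|\le C/J_g$. Then $\Phi_g$ is locally constant on $\Sigma_{g,c}$ for almost all $(g,c)$.*

*Proof.* Let $\chi\ge0$ be a smooth top degree form with compact support in the open set. Since $e$ is a submersion, $e_*\chi$ is a smooth $(n-1,n-1)$-form on $X$. Integration along fibres commutes with base change. So for every Borel function $F\ge0$ on $\mathbf C^n$,
$$\int_H\chi\int_{\Sigma_{g,c}}F\beta=\int_{\mathbf C^n}F\,\beta\wedge g^*(e_*\chi)\le C\int_{\mathbf C^n}F\beta^n .$$

The function $w=\log(1+|\Phi_g|^2)$ is subharmonic on the regular fibres, and $0\le w\le C-2\log J$. Let $\nu_g$ be the image in $\mathbf C^n$ of the positive measure $\int_H\chi\,dd^c(w|_{\Sigma_{g,c}})$. It is stationary. Integrating by parts on the fibres gives
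$$\int\phi_r\,d\nu_g=\int_H\chi\int_{\Sigma_{g,c}}w\,dd^c\phi_r\le \frac C{r^2}\int_{B_{2r}}(1-\log J)\,\beta^n .$$
Now $J$ is the norm of a holomorphic section of $g^*\det T_X$, so Lemma 2 applies to $\log J$. The right hand side is therefore $o(r^{2n})$, and $\nu_g=0$ almost surely. Thus $w$ is harmonic on almost every fibre, which forces $d\Phi_g=0$ there. ∎

Let $\Sigma_g^*\subset\Sigma_g$ be the open set where $J(z)\ne0$ and $c\in H^\circ$.

**Lemma 6.** *Almost surely, the $k$-plane $dg_z^{-1}(T^+_{c,t})\subset\mathbf C^n$ is locally constant on $\Sigma^*_g$.*

*Proof.* We apply Lemma 5 twice, over countably many small open sets covering $H^\circ$.

First let $\xi$ run through a local holomorphic frame of the bundle $c\mapsto H^0(c^*\Omega_X)$. The linear form $h=\xi(t)\circ dg_z$ is a bounded holomorphic function on $\Sigma_g$ with values in $(\mathbf C^n)^*$. By Lemma 5 it is locally constant on almost every fibre.

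On $\Sigma^*_g$ we can use $(t,c)$ as local coordinates and write $z=z(t,c)$. By continuity $\partial_th=0$ there. The forms $h$ give a basis of the annihilator of our plane.

Let a dot denote the derivative with respect to a coordinate of $H$. Since $\xi(\partial_tc)$ is a holomorphic 1-form on $P^1$, we have $h\cdot\partial_tz=0$. Since $h\cdot\dot z=\xi(\dot c)$ is a holomorphic function on $P^1$, we have $h\cdot\partial_t\dot z=0$. Differentiating the first relation gives
$$\dot h\cdot\partial_tz=0.$$
Also $\dot h$ does not depend on $t$. So, when the fibre is regular, the linear form $\dot h$ is constant on the component of $\Sigma_{g,c}$ under consideration. We now use the following.

**Fact.** For almost all $(g,c)$, a linear form $\lambda$ on $\mathbf C^n$ which is constant on a component of $\Sigma_{g,c}$ vanishes on $dg_z^{-1}(T^+_{c,t})$ at each point of that component where $J\ne0$.

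Given this, $\dot h$ lies in the span of the forms $h$ for almost all $c$, hence for all $c$. This span is therefore locally constant, as required.

It remains to prove the Fact. On a regular fibre we have the exact sequence
$$0\to T\Sigma_{g,c}\to\mathbf C^n\oplus TP^1\xrightarrow{\ dg-dc\ }c^*T_X\to0 .$$
On a given component, let $\Lambda$ be the space of linear forms that are constant there. For $\lambda\in\Lambda$, the covector $(\lambda,0)$ descends to a holomorphic section $\xi_\lambda$ of $c^*\Omega_X$ over the component. It satisfies $\xi_\lambda\circ dg=\lambda$, so $|\xi_\lambda|\le|\lambda|/J$.

Take for $\lambda$ the orthogonal projections onto $\Lambda$ of the coordinate forms. This choice is stationary. It is Borel, because $\Lambda$ is determined by the Taylor series of the curve at any of its points. Let $\sigma$ run through a local frame of the bundle $c\mapsto H^0(c^*T_X\otimes\mathcal O(-1))$. Then $\Phi=\xi_\lambda(\sigma)$ takes its values in the tautological bundle $\mathcal O(-1)\subset\mathbf C^2$, and $|\Phi|\le C/J$.

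By Lemma 5, $\Phi$ is a constant vector on the component. It belongs to the line $t\in P^1$, and $t$ is not constant near a point where $J\neq0$. So $\Phi=0$. The sections $\sigma$ generate $T^+_c\otimes\mathcal O(-1)$, hence $\xi_\lambda$ vanishes on $T_c^+$. ∎

### c) A bundle of projective spaces

**Proposition.** *Let $X$ be uniruled, with a dominating measure. Then $X$ has a finite étale cover $\hat X$ which is a $P^k$-bundle $\pi:\hat X\to W$ over a compact Kähler manifold, and this bundle has a holomorphic connection. Moreover, there are a $k$-plane $P\subset\mathbf C^n$ and a dominating measure on $\hat X$ for which $\pi\circ g$ is almost surely constant along $P$.*

In particular the maps induced on $\mathbf C^n/P$ give a dominating measure on $W$.

*Proof.* There are four steps.

*Step 1: finitely many directions.* By Lemma 6, $\tau$ factors through $e$ on a nonempty open set. So $\tau$ has rank $n$, and the closure $X'$ of its image is irreducible and generically finite over $X$. Choose a proper analytic subset $Z\subset X$ outside which $X'$ is an unramified cover, of degree $m$, contained in the image of $\tau$.

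For typical $g$, consider the $k$-planes $P\subset\mathbf C^n$ such that $dg_z(P)\in X'$ whenever $J(z)\ne0$. There are at most $m$ of them. Conversely, take $z$ with $J(z)\neq0$ and $g(z)\notin Z$, and a point of $X'$ over $g(z)$. Write it as $dg_z(P)$. By Lemma 6, and since $\Sigma_g\to\mathbf C^n$ is a submersion, $dg_{z'}(P)\in X'$ for $z'$ near $z$. By analytic continuation this holds wherever $J\ne0$.

So there are exactly $m$ such planes $P_1,\dots,P_m$. They form a translation invariant finite set, which by ergodicity does not depend on $g$.

Let $p:\hat X\to X$ be the normal finite cover extending $X'|_{X\setminus Z}$. By Riemann's extension theorem, $\tau$ and the maps $z\mapsto dg_z(P_i)$ define holomorphic lifts
$$\hat e:P^1\times H\to\hat X,\qquad \hat g_i:\mathbf C^n\to\hat X$$
of $e$ and $g$. Let $U$ be the image of $\hat e$. As $e$ is a submersion, $p$ has a local section through every point of $U$. As $\hat X$ is normal, $p$ is étale on $U$.

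*Step 2: the cover is étale.* We first show that
$$\hat g_i(z+P_i)\subset U\quad\text{for almost every }z. \tag{3}$$
Take $z$ with $J(z)\neq0$ such that $x=g(z)$ is very general and outside $Z$. Let $Y\subset U$ be the union of the curves $\hat e(P^1\times\{c\})$ that pass through $\hat x=\hat g_i(z)$. It is constructible.

It is also closed. Indeed, a Gromov limit of curves of $H$ through $x$ has a nonconstant component through $x$. This component is free, so by minimality it takes all the area. The curves therefore converge in $H$ after reparametrization. Thus $Y$ is a compact analytic set.

Write $\hat x=\tau(0,c)$. For $t$ small and $c'$ near $c$ with $c'(0)=x$, let $z(t,c')$ be the preimage of $c'(t)$ near $z$. By Lemma 6, $dg(P_i)=T^+_{c',t}$ at this point. Hence $\hat g_i(z(t,c'))=\hat e(t,c')\in Y$. Also $z(t,c')\in z+P_i$, because $c'$ is tangent to $T^+_{c'}$.

For fixed $t\ne0$, the map $c'\mapsto c'(t)$ has rank $k$, since the sections of $c^*T_X$ vanishing at 0 generate $T^+_{c,t}$. So the points $z(t,c')$ fill an open subset of $z+P_i$. By analytic continuation $\hat g_i(z+P_i)\subset Y$, which proves (3).

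Now let $D$ be a component of $Z$ of codimension one. By Lemma 4 there are a point $z_0$ and local coordinates at $z_0$ and $g(z_0)$ in which
$$g(\zeta)=(\zeta_1^d,\zeta_2,\dots,\zeta_n),\qquad Z=D=(x_1=0).$$
Put $R=(\zeta_1=0)$, and let $\varrho$ be the rotation multiplying $\zeta_1$ by $\exp(2\pi\sqrt{-1}/d)$. It permutes the lifts of $g$: we have $\hat g_i\circ\varrho=\hat g_{i'}$, that is $d\varrho(P_{i'})=P_i$. By continuity this relation also holds on $R$. The permutation $i\mapsto i'$ is the monodromy of $p$ around $D$.

If $P_i$ is tangent to $R$ at $z_0$, then $d\varrho_{z_0}$ fixes it, so $i'=i$. Otherwise $z+P_i$ meets $R$ near $z_0$ for all $z$ near $z_0$. By (3), $\hat g_i$ then sends some point $z_1\in R$ into $U$. Near $z_1$ we have $\hat g_i=p^{-1}\circ g$, which is invariant under $\varrho$. Again $i'=i$.

So $p$ is unramified in codimension one, hence étale by purity of the branch locus. We give $\hat X$ the metric $p^*\omega$ and the image of $\mu$ under $g\mapsto\hat g_1$. We write $g$ for $\hat g_1$ and $P$ for $P_1$. Outside $p^{-1}(Z)$ there is a tautological distribution $\mathcal F$ of rank $k$, and $\mathcal F=dg(P)$ wherever $J\neq0$. In particular $\mathcal F$ is integrable.

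*Step 3: the distribution is a direct summand.* Let $\mathrm{pr}$ be a linear projection of $\mathbf C^n$ onto $P$. Then $dg\circ\mathrm{pr}$ is a bounded holomorphic 1-form with values in $g^*T_{\hat X}$. Define a $(1,0)$-current $\Pi$ on $\hat X$, with values in $T_{\hat X}$, by
$$\delta\,\langle\Pi,\alpha\rangle\,\beta^n=M\big((dg\circ\mathrm{pr})\wedge g^*\alpha\big).$$
Here $\alpha$ is any smooth $(n-1,n)$-form with values in $T^*_{\hat X}$, and $\delta$ is the constant of (1) for $\hat X$.

If $\alpha=\bar\partial\gamma$, the form on the right is $\pm d\big((dg\circ\mathrm{pr})\wedge g^*\gamma\big)$, whose mean is zero. So $\bar\partial\Pi=0$, and $\Pi$ is a holomorphic endomorphism of $T_{\hat X}$ on all of $\hat X$.

Outside $p^{-1}(Z)$, test $\Pi$ on $\alpha=i_V\Omega\otimes\xi$, where $V$ is a vector field, $\xi$ a covector field and $\Omega$ a form of top degree. Where $J\ne0$,
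$$(dg\circ\mathrm{pr})\wedge g^*\alpha=\xi\big(dg\circ\mathrm{pr}\circ dg^{-1}(V)\big)\,g^*\Omega .$$
This vanishes if $\xi|_{\mathcal F}=0$, and equals $g^*(\xi(V)\Omega)$ if $V\in\mathcal F$. By (1), $\Pi$ is a projection onto $\mathcal F$ there.

The identity $\Pi^2=\Pi$ extends to $\hat X$, so $\Pi$ has constant rank. Thus $\mathcal F$ extends to a regular foliation, and $T_{\hat X}=\mathcal F\oplus\ker\Pi$.

*Step 4: the leaves.* The lifted curves of $H$ are tangent to $\mathcal F$. So the compact analytic set $Y$ of Step 2 lies in a leaf. It has dimension $k$, so it is the whole leaf.

Along the lift of a curve $c\in H^\circ$ through $\hat x$ we have $T_Y=T_c^+$, which is ample. Hence $Y$ is rationally connected, and therefore projective, and $-K_Y\cdot c\ge k+1$.

The normal bundle of a leaf is flat, so free curves of $Y$ are free in $\hat X$. Our curve thus has least area among the free curves of $Y$, and its family is unsplit at a general point. By Cho, Miyaoka and Shepherd-Barron [3], a projective manifold of dimension $k$ with such a family, of anticanonical degree at least $k+1$, is $P^k$.

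On a compact Kähler manifold, if one leaf of a regular holomorphic foliation is compact with finite holonomy, then all leaves are [13]. By Reeb stability the holonomy covers of the leaves are Kähler deformations of $Y$, hence projective spaces. Every automorphism of $P^k$ has a fixed point, so all holonomy groups are trivial.

The leaves are therefore the fibres of a $P^k$-bundle $\pi:\hat X\to W$. The fibre integral of $(p^*\omega)^{k+1}$ is a Kähler form on $W$, and $\ker\Pi$ is a holomorphic connection. ∎

### d) Conclusion

Two simple lemmas allow us to argue by induction.

**Lemma 7.** *If $X$ is not uniruled, every $g\in\mathcal B$ with $J\not\equiv0$ is a covering map, and $g^*\omega\ge\beta/C$.*

*Proof.* The canonical bundle of a compact Kähler manifold which is not uniruled is pseudo-effective. This is proved in [2] for projective manifolds and by Ou [12] in general. So there is a function $\psi$ on $X$, bounded above, such that $e^{2\psi}\omega^n$ has log-plurisubharmonic density in holomorphic coordinates.

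Then $\log J+\psi\circ g$ is plurisubharmonic, bounded above and not identically $-\infty$. It is constant, so $J$ is bounded below and $g^*\omega\ge\beta/C$. A local isometry from a complete manifold is a covering. ∎

**Lemma 8.** *On a product $F$ of projective spaces, every holomorphic connection on a $P^k$-bundle is flat. The bundle is then trivialized by parallel transport.*

*Proof.* The curvature is a section of $\Omega^2_F\otimes\mathrm{ad}$, where $\mathrm{ad}$ is the adjoint bundle. This bundle has a connection, so it is trivial on every rational curve. The curvature therefore vanishes along the rational curves on which $T_F$ is ample, and these cover $F$. ∎

Let $X$ be simply connected and of positive dimension, with a Brody map of maximal growth. It has a dominating measure by Lemma 1, and it is uniruled by Lemma 7. By the Proposition it is a $P^k$-bundle with connection over a simply connected manifold $W$, which again has a dominating measure. By induction $W$ is a product of projective spaces. By Lemma 8 so is $X$.

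Conversely, let $E$ be an elliptic curve. The composition
$$\mathbf C^k\to E^k\to(P^1)^k\to\mathrm{Sym}^kP^1=P^k \tag{4}$$
is periodic and surjective, so it is a Brody map of maximal growth. Taking products completes the proof of Theorem 1.

## 2. Theorem 2

Products of the maps (4) with the identity of $\mathbf C^a$ show that the condition is sufficient. By Lemma 1, both its necessity and the Corollary will follow once we show that a manifold with a dominating measure is in the list.

Consider the following property, which is unaffected by finite étale covers.

$(*)$ *The universal cover of $X$ is isomorphic to $\mathbf C^a\times F$, with $F$ a product of projective spaces, by a bi-Lipschitz biholomorphism.*

It is enough to prove $(*)$. Indeed, the deck transformations are then uniformly Lipschitz. They preserve the fibration by the compact factors, so they have the form $(u,y)\mapsto(b(u),\varphi_u(y))$. By Liouville's theorem $b$ is affine. The map $u\mapsto\varphi_u$ takes its values in a compact subset of the affine group $\mathrm{Aut}\,F$, so it is constant.

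The linear parts of the maps $b$ form a relatively compact group, which preserves a Hermitian metric on $\mathbf C^a$. The maps $\varphi$ also form a relatively compact group. It is conjugate into the isometry group of the standard Kähler–Einstein metric, which is a maximal compact subgroup of $\mathrm{Aut}\,F$.

We prove $(*)$ by induction on the dimension. Lemma 7 settles the case where $X$ is not uniruled. Otherwise we may assume that $X$ is the bundle $\pi:X\to W$ of the Proposition, and that $W$ satisfies $(*)$. Let $\mathcal E\to W$ be the principal bundle of isomorphisms from $P^k$ to the fibres. A map to $\mathcal E$ is *bounded* if its image is relatively compact.

**Lemma 9.** *Almost surely, the map $\bar g:\mathbf C^n/P\to W$ induced by $\pi\circ g$ has a bounded holomorphic lift to $\mathcal E$.*

We first explain how this completes the induction. Lift $\bar g$ to the universal cover $\tilde W=\mathbf C^a\times F$. The first component of the lift is Lipschitz, hence affine, and it is onto because $\bar g$ has maximal rank. Restrict $\bar g$ to an affine subspace mapped isomorphically onto $\mathbf C^a$. Lemma 9 then gives a bounded holomorphic section of $\mathcal E$ over the graph of a holomorphic map $\mathbf C^a\to F$.

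By Lemma 8 we can extend this section by parallel transport along the slices $\{u\}\times F$. These slices have bounded diameter. So we get a bounded holomorphic lift $A:\tilde W\to\mathcal E$ of the covering map, and $A$ has bounded differential by Cauchy's inequalities.

The covering $\tilde W\times P^k\to X$, $(w,y)\mapsto A(w)y$, then has bounded differential and Jacobian bounded below. This is $(*)$.

*Proof of Lemma 9.* We find a complement to $P$, build a lift along it, and then bound the lift.

*A complement.* Let $L=\det T_{X/W}$, with a curvature form $\theta$, and put $\rho=M(g^*\theta)$. Since $T_{X/W}$ is a direct summand of $T_X$ of rank $k$, we have $c_1(L)^{k+1}=0$ [15, Lemma 3.1]. By (2), $\rho^{k+1}=0$.

Let $\omega_W$ be a Kähler form on $W$ and put $\eta=M(g^*\pi^*\omega_W)$. The kernel of $\eta$ contains $P$. By (1) and (2), $\rho^k\wedge\eta^{n-k}\neq0$. So $\rho$ has rank $k$ and is nondegenerate on $P$. Its kernel $Q$ is thus a complement to $P$, and we view $\bar g$ as a map on $Q$.

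*A lift.* Given $k+3$ points of $P^k$, consider the homogeneous coordinates of the last one in the projective frame formed by the others. They are products of determinants, hence invariant polynomials, and they all have the same multidegree $(m_j)$. Their $(k+1)$-th powers define sections $s_0,\dots,s_k$ of $\bigotimes\mathrm{pr}_j^*L^{m_j}$ on the $(k+3)$-fold fibre product of $X$ over $W$.

Fix $p_0,\dots,p_{k+2}\in P$, and put
$$G(z)=\big(g(z+p_0),\dots,g(z+p_{k+2})\big),\qquad u=\tfrac12\log\sum\|s_i\circ G\|^2 .$$
The event $u\equiv-\infty$ is invariant, so it has probability 0 or 1. Suppose that it has probability 0. Then
$$S=dd^cu+\sum m_j\,g(\cdot+p_j)^*\theta$$
is a positive current, and the sum on the right has mean $(\sum m_j)\rho$.

For $v\in Q$, apply Lemma 3 to the constant positive form $\gamma$ that computes the trace of a $(1,1)$-form in the direction $v$. As $\rho\wedge\gamma=0$, we get $S\wedge\gamma=0$. In a local trivialization, $\log\sum|s_i\circ G|^2$ is thus harmonic in the direction $v$. So $[s_0\circ G:\dots:s_k\circ G]$ is constant along $Q$. Almost surely this holds for all $p_j$ in a countable dense subset of $P$ for which $u\not\equiv-\infty$.

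Almost surely $J(0)\neq0$. The restriction $y=g|_P$ then has maximal rank as a map to the fibre through $g(0)$, which we identify with $P^k$. Choose $p_0,\dots,p_{k+1}$ in the dense subset so that the points $y(p_j)$ form a projective frame.

For $v\in Q$ outside a proper analytic subset, the points $g(p_j+v)$ also form a frame. Let $A(v)\in\mathcal E$ be the isomorphism sending the first frame to the second. By what precedes, and by continuity in $p$,
$$g(p+v)=A(v)\,y(p)\qquad\text{for all }p\in P. \tag{5}$$
It remains to show that $A$ is bounded, for it then extends holomorphically to $Q$.

*The bound.* Write $y^*\omega^k=j\,\beta^k$ on $P$, so that $0\le j\le1$. Let $\langle\cdot\rangle$ denote the limit of averages on large balls of $P$. Apply the ergodic theorem to the action of $P$, which need not be ergodic, and recall that $j(0)>0$ almost surely. We find that almost surely $\langle j\rangle$ exists and is positive, and that the density $d_\epsilon$ of the set $(j<\epsilon)$ tends to 0 with $\epsilon$.

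Let $\nu$ be the probability on our fibre $P^k$ proportional to $\omega^k$. For $\varphi$ smooth, the form $(\varphi-\int\varphi\,d\nu)\,\omega^k$ is exact. Since $y$ is Lipschitz, Stokes' theorem gives
$$\langle(\varphi\circ y)\,j\rangle=\langle j\rangle\int\varphi\,d\nu .$$
By approximation this also holds for continuous $\varphi$.

Write $A(v)^*\omega^k=a_v\,\omega^k$. All fibres have the same volume, so $\int a_v\,d\nu=1$. By (5) and the inequality $g^*\omega\le\beta$, we have $(a_v\circ y)\,j\le1$. In particular $a_v\circ y\le1/\epsilon$ on the set $(j\ge\epsilon)$. Therefore
$$\langle j\rangle=\langle(a_v\circ y)\,j\rangle\le\langle j\rangle\int\min(a_v,1/\epsilon)\,d\nu+d_\epsilon .$$
Fix $\epsilon$ such that $d_\epsilon\le\langle j\rangle/2$. Then $\int\min(a_v,1/\epsilon)\,d\nu\ge\frac12$ for all $v$.

Suppose that a sequence $A(v_l)$ leaves every compact subset of $\mathcal E$. After extraction the base points converge, and in a local trivialization the normalized matrices of $A(v_l)$ tend to a nonzero singular matrix. Outside its kernel, the maps $A(v_l)$ converge locally uniformly to a map of rank less than $k$. So $a_{v_l}\to0$ almost everywhere. By dominated convergence, this contradicts the last inequality. ∎
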